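\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{tikz}
\usepackage[hmargin=2.9cm,vmargin=2.9cm]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\title{Linear Trace Identities Have Exponentially Many Terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the traces of any $t$ distinct conjugacy classes of a free
group, or of a closed orientable hyperbolic surface group, are linearly
independent functions of a representation into $\SL_n(\C)$ once
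$n\ge 101+200\ln t$. The lengths of the classes play no role. Thus every
nonzero element in the kernel of Goldman's trace map has $2^{\Omega(n)}$
terms. We also prove that a mixture of $t$ binary necklaces, of any
length, is determined by its moments of order $O(\log t)$, which is
optimal up to the constant.

Das and Kabiraj \cite{DK26} recently exhibited kernel elements with
$(2n)!$ terms. To our knowledge, no lower bound growing with $n$ was known.

The main tool is an isolation lemma for finite sets in affine space of any
dimension. It says that $t$ points which are rigid with respect to
equations of degree $c$ admit interpolation in degree $1+c\ln t$. The
points need not be isolated solutions of these equations. We prove the
lemma in positive characteristic and apply it to the Fourier invariants of
necklaces.
\end{abstract}

\section{Introduction}

Trace identities, whose structure was determined by Razmyslov \cite{Raz74}
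and Procesi \cite{Pro76}, are at the core of the invariant theory of
matrices. They also govern representations of free groups and surface
groups. For an element $\gamma$ of a group $\pi$, let $\tr_\gamma$ be the
function $\rho\mapsto\tr\rho(\gamma)$ on $\Hom(\pi,\SL_n(\C))$. It depends
only on the conjugacy class of $\gamma$. The linear extension of
$\gamma\mapsto\tr_\gamma$ to formal sums of conjugacy classes is Goldman's
trace map \cite{Gol86}.

A basic problem is to decide how few terms an element of its kernel can
have. Equivalently, given $t$ distinct conjugacy classes, how large must
$n$ be for their traces to become linearly independent? Is there a bound
that depends on $t$ alone?

\begin{definition}
A \emph{linear trace identity} of $\pi$ in dimension $n$ is a relation
\[
c_1\tr_{\gamma_1}+\cdots+c_t\tr_{\gamma_t}=0
\quad\text{on }\Hom(\pi,\SL_n(\C)),
\]
where $t\ge1$, the $\gamma_i\in\pi$ are pairwise non-conjugate, and the
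$c_i$ are nonzero complex numbers. We call $t$ its \emph{sparsity}.
\end{definition}

Goldman expected such identities to exist in every dimension. Das and
Kabiraj \cite{DK26} wrote down one of sparsity $(2n)!$ using the
Amitsur--Levitzki theorem. In dimension two there are identities of
sparsity two, due to Horowitz \cite{Hor72}. Lawton, Louder and McReynolds
\cite{LLM17} conjectured that free groups have identities of sparsity two
in every dimension (see also \cite[Problem 10.9]{Kap26}). For ordinary
polynomial identities, without traces, the following is known.

\begin{theorem}[Arvind, Mukhopadhyay and Raja \cite{AMR16}]\label{thm-amr}
A nonzero noncommutative polynomial over $\C$ with $t$ monomials does not
vanish identically on $k\times k$ matrices when $k\ge\log_2t+1$.
\end{theorem}

Their proof has two parts. By repeated halving, one of any $t$ binary words
can be told from the rest by its letters in $\log_2t$ positions. An
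automaton with one state for each gap between these positions then reads
off those letters.

Under a trace, a word of length $N$ cannot be told from its $N$ rotations.
Halving must then be applied to $tN$ words, and it gives dimension
$O(\log(tN))$, which is unbounded even for fixed $t$. One can try to work
with rotation invariants instead. Gr\"unbaum and Moore \cite{GM95} and
Pebody \cite{Peb04} showed that two distinct necklaces differ in the number
of occurrences of some pattern on at most six positions. Multiplying such
statistics isolates one of $t$ necklaces using $O(t)$ positions. But these
statistics are counts and not bits, so they give nothing to halve. Here we
replace halving by an algebraic argument and obtain a bound that is
logarithmic in $t$ and free of $N$.

\section{Main Result}

Our main theorem is the following.

\begin{theorem}\label{thm-main}
Let $\gamma_1,\ldots,\gamma_t$ be pairwise non-conjugate elements of a free
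group $F$. If $n\ge101+200\ln t$, then
$\tr_{\gamma_1},\ldots,\tr_{\gamma_t}$ are linearly independent on
$\Hom(F,\SL_n(\C))$.
\end{theorem}

Surface groups follow at once. Louder and Touikan \cite{LT18} proved that
if $\pi$ is a tower over a nonabelian free group $F$, then any finitely
many pairwise non-conjugate elements of $\pi$ remain so under some
retraction $\pi\to F$. The group of a closed orientable surface of genus at
least two is such a tower, over the group of an embedded one-holed torus.
Composing representations of $F$ with the retraction gives the next
statement.

\begin{corollary}
Let $\pi$ be a free group or the fundamental group of a closed orientable
surface of genus at least two. Every linear trace identity of $\pi$ in
dimension $n$ has sparsity greater than $e^{(n-101)/200}$.
\end{corollary}

Theorem~\ref{thm-main} rests on a statement about necklaces. For
$u\in\{0,1\}^N$, with positions indexed by $\Z_N$, and $J\subseteq\Z_N$, put
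\[
d_J(u)=\sum_{i\in\Z_N}\ \prod_{j\in J}u[i+j].
\]
The \emph{$k$-deck} of $u$ is the vector $(d_J(u))_{|J|\le k}$, including
the entry $d_\emptyset(u)=N$.

\begin{theorem}\label{thm-deck}
Let $u_1,\ldots,u_t\in\{0,1\}^N$, no two of which are rotations of each
other. If $k\ge50\lfloor1+2\ln t\rfloor$, then their $k$-decks are linearly
independent.
\end{theorem}

Call a distribution on $\{0,1\}^N$ a \emph{$t$-mixture} if it is obtained
by choosing one of at most $t$ words, with arbitrary probabilities, and
rotating it uniformly at random. Its moments are averages of the numbers
$d_J/N$, and the difference of two $t$-mixtures involves at most $2t$
necklaces. This gives a worst-case bound for the binary form of
heterogeneous multi-reference alignment, a problem studied for generic real
signals in \cite{PWBRS19}.

\begin{corollary}
Two $t$-mixtures on $\{0,1\}^N$ with the same moments of order at most
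$50+100\ln(2t)$ are equal.
\end{corollary}

\begin{remark}
Theorem~\ref{thm-deck} is optimal up to the constant. The $2^{k+1}$ words
$u\,0\,1^{k+2}\,0$, with $u\in\{0,1\}^{k+1}$, are distinct necklaces. The
sum of their $k$-decks, signed by the parity of $u$, is zero.

Theorem~\ref{thm-main} is optimal up to a factor $O(\log\log t)$. By
Cayley--Hamilton, the powers $a,\ldots,a^{n+1}$ of an $n\times n$ matrix are
linearly dependent. Hence
\[
\sum_{\sigma\in S_{n+1}}\operatorname{sgn}(\sigma)\,
\tr\bigl(b^2a^{\sigma(1)}\,ba^{\sigma(2)}\cdots ba^{\sigma(n+1)}\bigr)=0
\]
is a linear trace identity of sparsity $(n+1)!$. We do not close this gap.
The theorem rules out the conjecture of \cite{LLM17} mentioned above, but
it says nothing about small dimensions such as $n=3$. Linearity is
essential: if products of traces are allowed, Newton's formula for the
vanishing coefficient $e_{n+1}(a)$ is an identity with only
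$e^{O(\sqrt n)}$ terms.
\end{remark}

The proof has four steps. We turn an identity of a free group into one
among binary words. We prove a general isolation lemma. We check that
necklaces satisfy its hypothesis. Finally, we read the deck of a word from
its trace.

\subsubsection*{Passing to binary necklaces}

For a binary word $u$ and matrices $M_0,M_1$, let $u(M_0,M_1)$ be the
product obtained by replacing each letter $b$ of $u$ by $M_b$. Inverses are
removed by the familiar device of letting each generator become strongly
proximal.

\begin{claim}\label{cl-positive}
Suppose a free group has a linear trace identity of sparsity $t$ in
dimension $n\ge2k+1$. Then there are $1\le t'\le t$, nonzero constants
$c'_i$, and binary words $u_1,\ldots,u_{t'}$ of a common length $N\ge1$, no
two of which are rotations of each other, such that
\[
\sum_{i=1}^{t'}c'_i\,\tr u_i(M_0,M_1)=0
\]
for all complex $k\times k$ matrices $M_0,M_1$.
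\end{claim}

\begin{proof}
We may assume that the group is finitely generated. Represent each
$\gamma_i$ by a cyclically reduced word $w_i$ over the set $\Sigma$ of
generators and their inverses. No two of the $w_i$ are rotations of each
other. Let $\ell$ be their largest length. As $\tr_1=n\ne0$, we have
$\ell\ge1$.

Choose pairwise linearly independent vectors $v_z\in\C^2$ for
$z\in\Sigma$. Let $\varphi_z$ be the linear form with $\varphi_z(v_z)=1$
and $\varphi_z(v_{z^{-1}})=0$, and put $E_z=v_z\varphi_z$. Then $E_z$ and
$E_{z^{-1}}$ are complementary idempotents of rank one, and
$\varphi_z(v_{z'})=0$ only when $z'=z^{-1}$. For $\lambda\in\C^*$ and
arbitrary invertible $k\times k$ matrices $X_z$, $z\in\Sigma$, set
\[
\rho(z)=\Bigl(\lambda\,E_z\otimes X_z+
\lambda^{-1}E_{z^{-1}}\otimes (X_{z^{-1}})^{-1}\Bigr)
\oplus\frac{\det X_{z^{-1}}}{\det X_z}\oplus I_{n-2k-1}.
\]
We have $\rho(z)\rho(z^{-1})=I$ and $\det\rho(z)=1$, so $\rho$ is a
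representation into $\SL_n(\C)$.

For a word $w=z_1\cdots z_\ell$, the coefficient of $\lambda^\ell$ in
$\tr\rho(w)$ is $\kappa(w)\tr(X_{z_1}\cdots X_{z_\ell})$, where
\[
\kappa(w)=\prod_{j\in\Z_\ell}\varphi_{z_j}(v_{z_{j+1}}).
\]
This number is nonzero if $w$ is cyclically reduced. Shorter words do not
contribute to $\lambda^\ell$. Therefore
$\sum_{|w_i|=\ell}c_i\kappa(w_i)\tr w_i(X)=0$ for all invertible $X_z$, and
by continuity for all $X_z$.

Now number the letters of $\Sigma$, and substitute $M_0M_1^j$ for the
matrix of the $j$th letter. The letter $0$ marks the start of each code
block, so distinct necklaces stay distinct. Scaling $M_0$ and $M_1$ by a
common factor shows that the words of each length satisfy the identity
separately. We keep the words of one length.
\end{proof}

\subsubsection*{Isolating a point of a rigid set}

For a finite set $\Delta\subset\F^m$, let $I_c(\Delta)$ be the space of
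polynomials of degree at most $c$ that vanish on $\Delta$. Let
$V_c(\Delta)$ be their common zero set.

\begin{definition}
Let $\F$ be algebraically closed and let $c\ge1$ be an integer. A finite
set $\Gamma\subset\F^m$ is \emph{$c$-rigid} if no subset
$\Delta\subseteq\Gamma$ with at least two points lies in a single
irreducible component of $V_c(\Delta)$.
\end{definition}

Subsets of a $c$-rigid set are $c$-rigid. The bound in the next lemma does
not involve $m$.

\begin{lemma}\label{lem-isolate}
If $\Gamma\subset\F^m$ is $c$-rigid and has $t$ points, then every function
$\Gamma\to\F$ is the restriction of a polynomial of degree at most
$1+c\ln t$.
\end{lemma}

The plan is to create a polynomial of high multiplicity and then cut it
down to one point, as in the work of Angehrn and Siu \cite{AS95}. We use
Frobenius powers in place of multiplier ideals, in the manner of
\cite{HY03}; see \cite{HS26} for a recent use of Frobenius decompositions
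in interpolation. The centroid argument below is of a kind familiar from
stability thresholds \cite{BJ20}.

\begin{proof}
Let $\Delta\subseteq\Gamma$ have at least two points. For each component of
$V_c(\Delta)$, choose a polynomial that vanishes on it but not on all of
$\Delta$. By the Nullstellensatz, a power of their product lies in the
ideal generated by $I_c(\Delta)$. So we have an identity
\begin{equation}\label{eq-cert}
h_1h_2\cdots h_r=\sum_j b_ja_j,\qquad a_j\in I_c(\Delta),
\end{equation}
in which no $h_i$ vanishes on all of $\Delta$. Fix one such identity for
each $\Delta$. These identities are all that we use.

\smallskip
\emph{Reduction to a finite field.} Let $R$ be the subring of $\F$
generated by the following finitely many elements: the coordinates of the
points; the coefficients in the identities \eqref{eq-cert}; the inverse of
one nonzero coordinate of $P-P'$ for each pair $P\ne P'$ in $\Gamma$; and
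the inverse of one nonzero value on $\Delta$ of each $h_i$. The quotient of
$R$ by a maximal ideal is a finite field. In this quotient the points stay
distinct, and \eqref{eq-cert} keeps its stated properties. The lemma says
that a matrix of values of monomials has rank $t$, and rank cannot increase
under reduction. So we may assume that $\F$ is finite.

It is enough to find one point $P\in\Gamma$ and a polynomial $g$ of degree
at most $1+c\ln t$ that is nonzero at $P$ and zero on
$\Gamma\setminus\{P\}$. Removing $P$ and repeating then gives a triangular
basis of the functions on $\Gamma$.

Call the variables $y_1,\ldots,y_m$, and translate so that $0\in\Gamma$.
Fix $0<\varepsilon<1$. Leading monomials refer to the lexicographic order,
and $\ord_P$ is the order of vanishing at $P$.

\begin{claim}\label{cl-mult}
There are an integer $D\ge1$ and a polynomial $f$ with leading monomial
$(y_1\cdots y_m)^D$ such that $\deg f\le(m+1)D$ and
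$\ord_Pf\ge(m-\ln t-\varepsilon)D$ for all $P\in\Gamma$.
\end{claim}

To prove the claim, put
\[
\mu=\Bigl(\frac m{m+1}\Bigr)^m,\qquad
\theta=\Bigl(1-\frac\varepsilon m\Bigr)\frac m{m+1}\,t^{-1/m},
\]
so that $t\theta^m<\mu$. For a large integer $T$, consider the space of
polynomials of degree at most $T$ that vanish to order at least $\theta T$
at every point of $\Gamma$. Let $E$ be the set of leading exponents of its
nonzero members. The size of $E$ is the dimension of the space. Counting
linear conditions, we see that $E$ misses at most
$(t\theta^m+o(1))T^m/m!$ lattice points of the simplex
$\{e\in\mathbb{R}_{\ge0}^m:\sum e_i\le T\}$.

Suppose the centroid $\frac T{m+1}(1,\ldots,1)$ of this simplex is outside
the convex hull of $E$. Then some closed half-space contains the centroid
and misses $E$. Gr\"unbaum's inequality \cite{Gru60} says that a closed
half-space containing the centroid of a convex body in $\mathbb{R}^m$
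contains at least the fraction $\mu$ of its volume. The number of lattice
points in a convex subset of $[0,T]^m$ differs from its volume by
$O_m(T^{m-1})$. So $E$ misses at least $(\mu-o(1))T^m/m!$ lattice points of
the simplex, which is impossible for large $T$.

Thus the centroid is a convex combination of points of $E$, and the weights
can be taken rational. Hence there are $L$ elements of $E$, with
repetitions and with $m+1$ dividing $L$, whose sum is $(D,\ldots,D)$ for
$D=LT/(m+1)$. Let $f$ be the product of corresponding polynomials. Its
degree is at most $LT=(m+1)D$. Its order at each point of $\Gamma$ is at
least
\[
L\theta T=(m-\varepsilon)\,t^{-1/m}D\ge(m-\ln t-\varepsilon)D,
\]
because $mt^{-1/m}\ge m-\ln t$. This proves Claim~\ref{cl-mult}.

\smallskip
\emph{Cutting down.} Let $q>D$ be a power of $|\F|$. Below, constants in
$O(\cdot)$ are independent of $q$. For $P\in\Gamma$ put
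\[
\mathcal J_P=\bigl((y_1-P_1)^q,\ldots,(y_m-P_m)^q\bigr)
=(y_1^q-P_1,\ldots,y_m^q-P_m).
\]
Say that a polynomial $G$ is \emph{alive} at $P$ if $G\notin\mathcal J_P$,
and let $\mathcal A(G)$ be the set of points of $\Gamma$ at which $G$ is
alive. We use two facts.
\begin{enumerate}
\item[(a)] If $G$ is alive at $P$, then $\ord_PG\le m(q-1)$.
\item[(b)] We have $\mathcal A(hG)\subseteq\mathcal A(G)$. If
$P\in\mathcal A(G)$ and $h(P)\ne0$, then $P\in\mathcal A(hG)$, since $h$ is
a unit modulo $\mathcal J_P$.
\end{enumerate}

Start with $G=f^{\lfloor(q-1)/D\rfloor}$. All exponents in its leading
monomial are less than $q$, so it is alive at $0$. Its degree is at most
$(m+1)q$, and its order at each point of $\Gamma$ is at least
$(m-\ln t-\varepsilon)q-O(1)$. Writing $\Delta=\mathcal A(G)$ for the
current set, we apply the following steps for as long as possible.
\begin{enumerate}
\item If some $a\in I_c(\Delta)$ has $\mathcal A(aG)\ne\emptyset$, replace
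$G$ by $aG$.
\item If step 1 does not apply and $|\Delta|\ge2$, take the identity
\eqref{eq-cert} for $\Delta$. Each $a_jG$ is alive nowhere on $\Gamma$, so
the same holds for $h_1\cdots h_rG$. Let $i$ be the first index with
$\mathcal A(h_1\cdots h_iG)\ne\Delta$, and replace $G$ by
$h_1\cdots h_iG$.
\end{enumerate}

In step 2, the polynomial $h_1\cdots h_{i-1}G$ is alive on all of $\Delta$,
and $h_i$ is nonzero somewhere on $\Delta$. By (b), the new set
$\mathcal A(G)$ is a nonempty proper subset of $\Delta$. So step 2 occurs
fewer than $t$ times, and it adds $O(1)$ to the degree in all.

The set $\mathcal A(G)$ is never empty, and a point in it has been in it
from the start. Every use of step 1 has therefore raised the order of $G$
at this point by at least one. By (a), step 1 occurs at most
$(\ln t+\varepsilon)q+O(1)$ times. So the process stops, with
\[
\deg G\le(m+1)q+c(\ln t+\varepsilon)q+O(1).
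\]
At the end $\mathcal A(G)$ is a single point $P$, and step 1 does not
apply. In particular $(y_i-P_i)G\in\mathcal J_P$ for every $i$. It follows
that
\[
G\equiv\alpha\prod_{i=1}^m(y_i-P_i)^{q-1}\pmod{\mathcal J_P}
\quad\text{for some }\alpha\ne0.
\]

\emph{Extracting the isolating polynomial.} Write
\[
G=\sum_{e\in\{0,\ldots,q-1\}^m}g_e(y_1^q,\ldots,y_m^q)\,y^e,
\qquad g=g_{(q-1,\ldots,q-1)}.
\]
For each $Q\in\Gamma$, these monomials $y^e$ are a basis modulo
$\mathcal J_Q$, and $G\equiv\sum_eg_e(Q)y^e$ modulo $\mathcal J_Q$. Hence
$g(P)=\alpha$, and $g(Q)=0$ for $Q\ne P$. Finally,
\[
\deg g\le\frac{\deg G-m(q-1)}q\le1+c(\ln t+\varepsilon)+O(1/q).
\]
The degree is an integer. Taking $\varepsilon$ small and then $q$ large, we
get $\deg g\le1+c\ln t$.
\end{proof}

\begin{remark}
Any set of isolated common zeros of polynomials of degree at most $c$ is
$c$-rigid. For subsets of $\{0,1\}^m$, Lemma~\ref{lem-isolate} gives the
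degree bound that comes from halving, up to a constant factor. For subsets
of a complete intersection of quadrics, the sharp bound $\log_2t$ is
predicted by the Eisenbud--Green--Harris conjecture \cite{EGH96}, recently
proved in characteristic zero \cite{OAI26}. We need the weaker hypothesis of
rigidity, because we do not know that the points used below are isolated
solutions of equations of bounded degree.
\end{remark}

\subsubsection*{Rigidity of necklaces}

Let $\zeta=e^{2\pi\sqrt{-1}/N}$. For $u\in\{0,1\}^N$ and $s\in\Z_N$, put
$\hat u(s)=\frac1N\sum_iu[i]\zeta^{-si}$. We need three facts.
\begin{enumerate}
\item[(F1)] Since $u[i]^2=u[i]$, we have
$\sum_a\hat u(a)\hat u(s-a)=\hat u(s)$.
\item[(F2)] If $s$ and $s'$ generate the same subgroup $\langle s\rangle$,
then $\hat u(s)$ and $\hat u(s')$ are Galois conjugates, so they vanish
together. Also $\hat u(-s)=\overline{\hat u(s)}$.
\item[(F3)] Every element of a finite cyclic group is a sum of at most
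three generators. Indeed, modulo an odd prime power every residue is a sum
of two units, and also of three. Modulo a power of $2$, even residues are
sums of two units and odd residues are sums of three. Now apply the Chinese
remainder theorem.
\end{enumerate}

For multisets of elements of $\Z_N$, we write $A+B$ for the union with
multiplicities and $-A$ for the multiset of negatives. A multiset $M$ is
\emph{balanced} if its elements sum to zero. In that case
\[
Y_M(u)=\prod_{s\in M}\hat u(s)
\]
is a rotation-invariant polynomial of degree $|M|$ in the bits of $u$.

The next lemma is the theorem of \cite{GM95,Peb04}, with $7$ in place of
$6$. We include a proof.

\begin{lemma}\label{lem-two}
If $Y_M(u)=Y_M(u')$ for all balanced $M$ with $|M|\le7$, then $u'$ is a
rotation of $u$.
\end{lemma}

\begin{proof}
Taking $M=\{s,-s\}$ shows that $\hat u$ and $\hat u'$ have the same support
$S$. For $s\in S$ put $\tau(s)=\hat u'(s)/\hat u(s)$. The product of $\tau$
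over any balanced multiset of at most seven elements of $S$ is $1$. In
particular, $\tau(-s)=\tau(s)^{-1}$.

By (F2) and (F3), each $a\in\bigcup_{s\in S}\langle s\rangle$ is a sum of
at most three elements of $S$. Define $\tau(a)$ as the product of $\tau$
over them. The relations of size at most six show that this is well
defined. Those of size at most seven give $\tau(a+s)=\tau(a)\tau(s)$ for
$s\in S$ and $a\in\langle s\rangle$. So $\tau$ is a character on each
$\langle s\rangle$, say $\tau(a)=\zeta^{g_sa}$ there.

Let $n_s$ be the order of $s$. The subgroup
$\langle s\rangle\cap\langle s'\rangle$ has order $\gcd(n_s,n_{s'})$, so
$g_s\equiv g_{s'}$ modulo this number. By the Chinese remainder theorem
there is an integer $g$ with $g\equiv g_s\pmod{n_s}$ for all $s\in S$. Then
$\hat u'(s)=\zeta^{gs}\hat u(s)$ for every $s$, which means that
$u'[i]=u[i+g]$.
\end{proof}

Let $Y(u)$ be the point whose coordinates are the $Y_M(u)$, for all
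balanced $M$ with $|M|\le50$. By Lemma~\ref{lem-two}, distinct necklaces
give distinct points.

\begin{lemma}\label{lem-rigid}
The set $\{Y(u):u\in\{0,1\}^N\}$ is $2$-rigid.
\end{lemma}

\begin{proof}
Let $U$ be a nonempty set of words, and suppose that $\Delta=Y(U)$ lies in
an irreducible component $Z$ of $V_2(\Delta)$. We must show that $\Delta$
is a single point.

Let $K$ be the function field of $Z$, and let $y_M\in K$ be the coordinate
functions. Every relation of degree at most two that holds among the $Y_M$
on $U$ also holds among the $y_M$. In particular, for balanced $A$ and $B$,
\begin{equation}\label{eq-mult}
y_{A+B}=y_Ay_B\qquad\text{if }|A|+|B|\le50.
\end{equation}
By (F1), for every multiset $Q$ with $|Q|\le2$ and sum $-s$,
\begin{equation}\label{eq-bool}
\sum_{a\in\Z_N}y_{\{a,s-a\}+Q}=y_{\{s\}+Q}.
\end{equation}
Let $S$ be the set of $s$ such that $\hat u(s)\ne0$ for some $u\in U$. By
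(F2), if $s\in S$ then $S$ contains every generator of $\langle s\rangle$.

\begin{claim}\label{cl-support}
For balanced $M$ with $|M|\le50$, we have $y_M\ne0$ if and only if all
elements of $M$ lie in $S$.
\end{claim}

If $M$ has an element outside $S$, then $Y_M=0$ on $U$, so $y_M=0$. For
$s\in S$, the coordinate $Y_{\{s,-s\}}=|\hat u(s)|^2$ is nonzero at some
point of $\Delta\subseteq Z$, so $y_{\{s,-s\}}\ne0$. If all elements of $M$
lie in $S$, split $M=M'+M''$ with $|M'|,|M''|\le25$. A quadratic relation
followed by \eqref{eq-mult} gives
\[
y_M\,y_{-M}=y_{M'+(-M')}\,y_{M''+(-M'')}=\prod_{s\in M}y_{\{s,-s\}}\ne0.
\]
This proves the claim.

\smallskip
Now fix any $\C$-linear derivation $\delta:K\to K$.

\begin{claim}\label{cl-log}
There is a function $\ell:\Z_N\to K$ such that
$\delta y_M=\bigl(\sum_{s\in M}\ell(s)\bigr)y_M$ for all balanced $M$ with
$|M|\le7$.
\end{claim}

Put $\ell=0$ outside $S$. If $M$ has an element outside $S$, both sides
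vanish. For balanced multisets $M$ of at most $50$ elements of $S$, put
$L(M)=\delta y_M/y_M$. By \eqref{eq-mult}, $L$ is additive in this range of
sizes.

For $s\in S$ and $j\in\Z_N$, use (F3) to choose a multiset $W(s,j)$ of at
most three generators of $\langle s\rangle$ with sum $js$. The multisets
\[
A(s,j)=W(s,j)+\{s\}+(-W(s,j+1)),\qquad B(s,j)=W(s,j)+(-W(s,j))
\]
are balanced, consist of elements of $S$, and have size at most seven.
Define
\[
\ell(s)=\frac1N\sum_{j\in\Z_N}\bigl(L(A(s,j))-L(B(s,j))\bigr).
\]
Let $M$ be a balanced multiset of at most seven elements of $S$. Each
$M_j=\sum_{s\in M}W(s,j)$ is balanced, and
\[
\sum_{s\in M}A(s,j)=M_j+M+(-M_{j+1}),\qquad
\sum_{s\in M}B(s,j+1)=M_{j+1}+(-M_{j+1}).
\]
Both multisets have size at most $49$. Applying $L$ and subtracting, we get
\[
\sum_{s\in M}\bigl(L(A(s,j))-L(B(s,j+1))\bigr)=L(M)+L(M_j)-L(M_{j+1}).
\]
Averaging over $j\in\Z_N$ gives $\sum_{s\in M}\ell(s)=L(M)$, as claimed.

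\begin{claim}\label{cl-zero}
We have $\ell(s)=0$ for all $s\in S$.
\end{claim}

Apply $\delta$ to \eqref{eq-bool}, and subtract \eqref{eq-bool} multiplied
by $\sum_{b\in Q}\ell(b)$. By the symmetry $a\leftrightarrow s-a$, the
result is
\begin{equation}\label{eq-lin}
2\sum_a\ell(a)\,y_{\{a,s-a\}+Q}=\ell(s)\,y_{\{s\}+Q}.
\end{equation}
Put $\beta_s=\sum_a\ell(a)\,y_{\{a,s-a,-s\}}$. With $Q=\{-s\}$, equation
\eqref{eq-lin} says that $2\beta_s=\ell(s)y_{\{s,-s\}}$. Next use
\eqref{eq-lin} with $s-b$ in place of $s$ and with $Q=\{b,-s\}$, and sum
over $b$:
\[
2\sum_a\ell(a)\sum_by_{\{b,s-a-b,a,-s\}}
=\sum_b\ell(s-b)\,y_{\{s-b,b,-s\}}=\beta_s.
\]
By \eqref{eq-bool}, the inner sum on the left is $y_{\{s-a,a,-s\}}$, so the
left side equals $2\beta_s$. Hence $\beta_s=0$. As $y_{\{s,-s\}}\ne0$ for
$s\in S$, the claim follows.

\smallskip
By Claims \ref{cl-log} and \ref{cl-zero}, every $\C$-linear derivation of
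$K$ kills $y_M$ when $|M|\le7$. So these $y_M$ are algebraic over $\C$, and
therefore constant on $Z$. Lemma~\ref{lem-two} now shows that all words in
$U$ are rotations of each other. Thus $|\Delta|=1$.
\end{proof}

\subsubsection*{Cyclic automaton construction}

To read the deck from traces we use the substitution automaton of
\cite{AMR16}, closed up into a cycle. It has states $q_1,\ldots,q_j$. In
state $q_i$ it may read either letter and stay, with weight $\xi_i$. On the
letter $1$ it may instead move to the next state of the cycle, with weight
$\eta$. The weights are commuting variables.

\begin{center}
\begin{tikzpicture}
\node(1) at (0,0)[shape=circle,draw] {$q_1$};
\node(2) at (2.2,0)[shape=circle,draw] {$q_2$};
\node(3) at (4.4,0) {$\cdots$};
\node(4) at (6.6,0)[shape=circle,draw] {$q_j$};
\path [->]
 (1) edge node [above] {$\eta$} (2)
 (2) edge node [above] {$\eta$} (3)
 (3) edge node [above] {$\eta$} (4)
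 (4) edge [bend left=25] node [below] {$\eta$} (1)
 (1) edge [loop above] node [above] {$\xi_1$} ()
 (2) edge [loop above] node [above] {$\xi_2$} ()
 (4) edge [loop above] node [above] {$\xi_j$} ();
\end{tikzpicture}
\end{center}

Its transition matrices are
\[
M_0=\begin{pmatrix}\xi_1&&&\\&\xi_2&&\\&&\ddots&\\&&&\xi_j\end{pmatrix},
\qquad
M_1=\begin{pmatrix}\xi_1&\eta&&\\&\xi_2&\ddots&\\&&\ddots&\eta\\
\eta&&&\xi_j\end{pmatrix},
\]
where $M_1=(\xi_1+\eta)$ if $j=1$.

\begin{proposition}\label{prop}
Let $J=\{p_1<\cdots<p_j\}\subseteq\{0,\ldots,N-1\}$ be nonempty, and put
$p_0=p_j-N$. For every $u\in\{0,1\}^N$, the coefficient of
$\eta^j\prod_{i=1}^j\xi_i^{\,p_i-p_{i-1}-1}$ in $\tr u(M_0,M_1)$ is
$d_J(u)$.
\end{proposition}

\begin{proof}
The trace is the total weight of the closed runs on $u$. A closed run with
exactly $j$ moves goes around the cycle once. It is determined by the
positions at which it leaves $q_1,\ldots,q_j$, and these positions must
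carry the letter $1$. The exponent of $\xi_i$ is the number of positions
strictly between the move into $q_i$ and the move out of it, counted
cyclically. So the run has the given weight exactly when these positions
are $g+p_1,\ldots,g+p_j$ for some $g\in\Z_N$. The number of such runs is
$d_J(u)$.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{thm-deck}]
By Lemmas \ref{lem-two} and \ref{lem-rigid}, the points
$Y(u_1),\ldots,Y(u_t)$ are distinct and form a $2$-rigid set. By
Lemma~\ref{lem-isolate}, for each $i$ there is a polynomial $g_i$ of degree
at most $\lfloor1+2\ln t\rfloor$ that equals $1$ at $Y(u_i)$ and $0$ at the
other points.

The function $g_i(Y(u))$ is a rotation-invariant polynomial of degree at
most $k$ in the bits of $u$. Make its monomials multilinear and average
over rotations. This writes it, on $\{0,1\}^N$, as a linear combination of
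the $d_J$ with $|J|\le k$. So there is a linear form that equals $1$ on the
$k$-deck of $u_i$ and $0$ on the other $k$-decks. The decks are therefore
linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Put $k=50\lfloor1+2\ln t\rfloor$, so that $n\ge2k+1$. If the traces were
dependent, we would have a linear trace identity of sparsity at most $t$.
Claim~\ref{cl-positive} then gives at most $t$ distinct binary necklaces
$u_i$ of a common length $N\ge1$, and nonzero constants $c'_i$, such that
\[
\sum_ic'_i\,\tr u_i(M_0,M_1)=0
\]
on $k\times k$ matrices. Padding with zeros shows that the same identity
holds on all smaller matrices.

The $1\times1$ matrices $M_0=M_1=(1)$ give $\sum_ic'_i=0$, and hence
$\sum_ic'_id_\emptyset(u_i)=0$. For $1\le|J|\le k$, substitute the matrices
of the cyclic automaton with $|J|$ states. By Proposition~\ref{prop}, we
get $\sum_ic'_id_J(u_i)=0$. So the $k$-decks of the $u_i$ are linearly
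dependent, which contradicts Theorem~\ref{thm-deck}.
\end{proof}

\end{document}
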